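# A short proof of the Kelly–Saito comparison theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kelly and Saito proved that, over a finite field, the difference between motivic homology and étale motivic homology is weight homology. Their proof rests on the Bloch–Kato conjecture and on the Kerz–Saito proof of Kato's conjecture, and so on Deligne's weights and Gabber's alterations. We give a direct proof without these tools. Its geometric content is that the norm map of a generalized Jacobian has connected fibres. The key step also works at the characteristic, and Kato's conjecture for smooth projective varieties over finite fields becomes a corollary.

## 1. Introduction

### 1.1. The theorem

Let $k$ be a perfect field of exponential characteristic $p$, and put $G=\operatorname{Gal}(\bar k/k)$. Let $(R,\Lambda,e)$ be one of
$$(\mathbb Z/n,\ \mathbb Z/n,\ 1)\quad\text{with } n \text{ prime to } p,\qquad\qquad (\mathbb Z[1/p],\ \mathbb Q/\mathbb Z[1/p],\ 2).$$
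Let $\alpha^*:DM^{\rm eff}(k,R)\to DM^{\rm eff}_{\text{ét}}(k,R)$ be the change of topology on unbounded effective motives, with right adjoint $\alpha_*$. Put
$$H^M_i(M,R)=\operatorname{Hom}(R[i],M),\qquad H^{M,\text{ét}}_i(M,R)=\operatorname{Hom}(R[i],\alpha_*\alpha^*M).$$

Write $c(X)$ for the set of connected components of a smooth scheme $X$. Then $X\mapsto\Lambda^{c(X)}$ is a functor on finite correspondences: a correspondence between connected schemes acts by its degree over the source. For a bounded complex $X_\bullet$ of smooth schemes and $R$-linear correspondences, put
$$H^W_i(M(X_\bullet),\Lambda)=H_i\big(\Lambda^{c(X_\bullet)}\big).\tag{1}$$
The right side vanishes on the homotopy and Mayer–Vietoris complexes, so (1) defines a homological functor on $DM^{\rm eff}_{gm}(k,R)$. On a smooth projective $X$ it gives $\Lambda^{c(X)}$ in degree $0$ and zero in other degrees. These are the properties that define *weight homology* in [KS, §2.2]; we index it homologically. That they determine the functor comes from Bondarko's theory [Bo], which is needed only for that definition to make sense.

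**Theorem A** (Kelly–Saito [KS, Theorem 4.2]).

1. *If $k$ is algebraically closed, then $\alpha^*:H^M_i(M,R)\to H^{M,\text{ét}}_i(M,R)$ is an isomorphism for all $i$ and all $M\in DM^{\rm eff}(k,R)$.*
2. *If $k$ is finite, there is a canonical long exact sequence, functorial in $M\in DM^{\rm eff}_{gm}(k,R)$,*
$$\cdots\to H^M_i(M,R)\xrightarrow{\alpha^*}H^{M,\text{ét}}_i(M,R)\to H^W_{i+e}(M,\Lambda)\to H^M_{i-1}(M,R)\to\cdots.$$

**A correction of index.** The arXiv version of [KS] prints $H^W_{i+1}$ for both rings. For $R=\mathbb Z[1/p]$ it must be $H^W_{i+2}$, as above. Indeed, for $M=R$ we have $H^{M,\text{ét}}_{-1}=H^1(G,R)=0$ and $H^M_{-2}=0$, whereas $H^W_0=\Lambda=H^2(G,R)$. The extra shift is the Bockstein.

### 1.2. Previous work, and what is new

Part (1) goes back to Suslin and Voevodsky [SV]. It is derived in [KS] from Bloch–Kato, but it follows in a few lines from standard facts, as we recall in §6. We claim no novelty there.

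The substance is part (2), and the only proof we know of is that of [KS]. It reduces to smooth projective varieties by Gabber's alterations and identifies $\alpha^*$ with a cycle map by a theorem of Ivorra. It then quotes the bijectivity of that map from Kerz–Saito [KeS, Theorem 9.3]. This last theorem contains the difficulty. Its proof builds on Jannsen–Saito [JS] and uses Bloch–Kato, Deligne's weights, alterations, and a construction of pull-backs on Kato homology.

Our contribution is a direct proof of the following statement, from which part (2) follows formally.

**Theorem B.** *Let $k$ be finite, $X$ smooth over $k$, and $\Lambda$ any torsion abelian group. The degree map*
$$\big(\operatorname{Cor}_{\bar k}(\Delta^\bullet_{\bar k},X_{\bar k})\otimes\Lambda\big)_G\longrightarrow\Lambda^{c(X)}$$
*is a quasi-isomorphism, the target being placed in degree $0$.*

The source is Geisser's Kato–Suslin complex, and Theorem B is the torsion case of a conjecture of his [Ge1]. For torsion prime to $p$ it was known as a consequence of the Kerz–Saito theorem ([Ge1], [KS, §3.2]). For $p$-torsion we know of no earlier proof that does not assume resolution of singularities.

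The idea is this. The failure of Galois descent is measured by presheaves whose sections die over $\bar k$. Such a section kills every zero-cycle that is a norm from a large finite extension of $k$. The norm map of a Jacobian has connected fibres, so zero-cycles of degree $0$ become norms over *regular* field extensions. Regular extensions do not change fields of constants, and this lets us replace $X$ by its scheme of constants.

The pattern of combining a rigidity theorem with a computation of Ext groups comes from [SV]. The idea of using reduced motives in this problem is due to Kahn (see [KS]), and the functor $\pi_0$ on motives is due to Ayoub and Barbieri-Viale [ABV]. The new steps are Propositions 4 and 6.

### 1.3. Results used for Theorem B

Besides textbook facts on smooth morphisms, Weil restrictions and Picard schemes of curves, we use four results.

**(F1)** A homotopy invariant presheaf with transfers that vanishes on all function fields over $k$ is Zariski-locally zero [MVW, Corollary 11.2].

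**(F2)** Let $Y$ be a smooth connected affine curve over a field, with regular compactification $\hat Y$ and reduced boundary $S$. Then the Suslin homology $H^S_0(Y)$ is the group $\operatorname{Pic}(\hat Y,S)$ of line bundles trivialized along $S$ ([SV, Theorem 3.1], [MVW, Theorem 7.16]).

**(F3)** (Bertini.) Let $Y$ be a smooth, geometrically connected affine variety of positive dimension over an infinite field. Any finite set of closed points of $Y$ with separable residue fields lies on a smooth, geometrically connected closed curve [KA].

**(F4)** A smooth, geometrically connected variety over a finite field has points over all extensions of large degree [LW], and hence has a zero-cycle of degree $1$.

## 2. Reduced complexes

Schemes are separated and of finite type over the field in question, and connected schemes are nonempty. A *presheaf* is a presheaf of abelian groups with transfers on smooth $k$-schemes. Presheaves form an abelian category in which the objects $\mathbb Z_{tr}(X)=\operatorname{Cor}(-,X)$ are projective. In §§2–5, Ext groups and derived categories refer to this category; nothing is sheafified. Complexes are indexed homologically.

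The Suslin complex of $F$ has terms $C_mF=F(-\times\Delta^m)$, and its homology presheaves are homotopy invariant [MVW, 2.19]. The value of $F$ on a function field is the colimit of its values on smooth models.

Let $\pi_0U$ be the étale $k$-scheme of constants of a smooth scheme $U$. For $Y$ étale over $k$ we have $\operatorname{Cor}(U,Y)=\operatorname{Cor}(\pi_0U,Y)$, since both groups are free on the components of $U\times Y$. So $\pi_0$ is a functor on correspondences, and $U\to\pi_0U$ is natural. Put
$$F^0(U)=F(\pi_0U).$$
The functor $F\mapsto F^0$ is exact, and there is a natural map $F^0\to F$. Call $F$ *Artin* if this map is an isomorphism. Each $F^0$ is Artin, and Artin presheaves are homotopy invariant.

**Definition.** A complex $N$ of presheaves is *reduced* if $\operatorname{Hom}(N,A[i])=0$ in the derived category for all Artin $A$ and all $i$. A map with reduced cone is a *$\pi_0$-equivalence*.

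Reduced complexes are stable under shifts, cones and direct sums. Hence they are stable under sequential colimits and under derived tensor product with an abelian group. By the hyper-Ext spectral sequences, a bounded below complex is reduced if its terms are reduced, or if its homology presheaves are.

**Lemma 1.** *The maps $\mathbb Z_{tr}(X)\to\mathbb Z_{tr}(\pi_0X)$ and $F\to C_*F$ are $\pi_0$-equivalences.*

*Proof.* The first assertion follows from projectivity and Yoneda's lemma.

For the second, let $A$ be Artin. The functor $C_1$ is exact, and the two faces $d_0,d_1:C_1A\to A$ agree. So every map $u:F'\to A[i]$ in the derived category satisfies
$$ud_0=d_0C_1(u)=d_1C_1(u)=ud_1.$$
Thus $\mathbb A^1$-homotopic maps of presheaves induce the same map on $\operatorname{Ext}^*(-,A)$. Contracting $\Delta^m$ linearly to a vertex shows that the split injection $F\to C_mF$ is an $\mathbb A^1$-homotopy equivalence. So each $C_mF/F$ is reduced. These quotients form a complex quasi-isomorphic to the cone of $F\to C_*F$. ∎

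## 3. Covers with split fibres

**Definition.** A *cover* is a smooth morphism each of whose fibres has a connected component that is geometrically connected. (Such fibres are called *split* in [Sk].) A presheaf $F$ is *locally zero* if every section $a\in F(U)$ vanishes on some cover of $U$.

Covers are stable under base change. They are stable under composition, because a tower of regular field extensions is regular. A finite Zariski covering $\coprod U_j\to U$ is a cover. Subobjects and direct sums of locally zero presheaves are locally zero.

**Lemma 2.** *Let $Z\to T$ be finite and $Y\to Z$ a cover. There is a cover $T'\to T$ such that $Z\times_TT'\to Z$ factors through $Y$.*

*Proof.* We may assume $T$ affine. We first reduce to the case where $Z$ is finite free over $T$ and $Y$ is affine.

Choosing monic equations for generators of $\mathcal O(Z)$, embed $Z$ as a closed subscheme of a finite free $T$-scheme $Z_1$. Cover $Y$ by finitely many affine opens with standard smooth presentations over $Z$, and lift these to smooth affine $Z_1$-schemes [EGA, 18.1.1]. Let $Y_1$ be the disjoint union of these lifts and of finitely many affine opens covering $Z_1\setminus Z$. Then $Y_1\to Z_1$ is an affine cover, and its restriction to $Z$ factors through $Y$. So it suffices to treat $Y_1\to Z_1$.

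Now take for $T'$ the Weil restriction $\operatorname{Res}_{Z/T}Y$. It is smooth and affine over $T$ [BLR, §7.6], and it comes with a $Z$-morphism $Z\times_TT'\to Y$. It remains to check its fibres.

Fix $t\in T$. Over each point of $Z_t$ choose a geometrically connected component of the fibre of $Y$. Their union is an open subscheme $Y^\circ\subset Y_t$, and $\operatorname{Res}_{Z_t/t}Y^\circ$ is open in $T'_t$. Over an algebraic closure of $k(t)$, the scheme $Z_t$ becomes a disjoint union of thickened points. By infinitesimal lifting, $\operatorname{Res}_{Z_t/t}Y^\circ$ then becomes an iterated affine-space bundle over the product of the fibres of $Y^\circ$ at these points. So it is geometrically irreducible, and $T'\to T$ is a cover. ∎

For a cover $V\to U$ of a smooth scheme, put $V_m=V\times_U\dots\times_UV$ ($m$ factors), with $V_0=U$. Let $\check C(V/U)$ be the augmented Čech complex, with $\mathbb Z_{tr}(V_m)$ in degree $m\ge0$.

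**Lemma 3.** *(a) The homology presheaves of $\check C(V/U)$ are locally zero. (b) The complex $\check C(V/U)$ is reduced.*

*Proof.* (a) We adapt Voevodsky's argument for Nisnevich covers [V1, 3.1.3]. Let $\gamma\in\operatorname{Cor}(T,V_m)$ have zero Čech differential. The image $Z\subset T\times U$ of its support is closed and finite over $T$. Apply Lemma 2 to $Z\times_UV\to Z$. After pulling back $\gamma$ and $Z$ to a cover of $T$, we may assume that $Z\to U$ lifts to $s:Z\to V$.

The correspondences supported on the closed subschemes $Z\times_UV_j\subset T\times V_j$ form a subcomplex of $\check C(V/U)(T)$ containing $\gamma$. Push-forward along
$$Z\times_UV_j\to Z\times_UV_{j+1},\qquad(z,v)\mapsto(z,s(z),v),$$
is a contracting homotopy of this subcomplex. So $\gamma$ is a boundary.

(b) We must show that $A(V_\bullet)$ is exact for Artin $A$. We may assume $U$ connected. Let $V'$ be a component of $V$ with geometrically connected generic fibre. For any $W$ smooth over $U$, the projection $V'\times_UW\to W$ is smooth with geometrically connected generic fibres, so it induces an isomorphism on $\pi_0$. Hence
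$$A(V_\bullet)\cong A(V'\times_UV_\bullet).$$
The right side is the augmented Čech complex of $V'\times_UV\to V'$. This morphism has a section, so the complex is exact. ∎

**Proposition 4.** *A locally zero presheaf is reduced.*

*Proof.* Fix an Artin presheaf $A$. We show by induction on $m$ that $\operatorname{Ext}^m(F,A)=0$ for all locally zero $F$. This is trivial for $m<0$.

For each section $a\in F(U)$, choose a cover $V\to U$ killing it. This gives a map of complexes $\check C(V/U)\to F$. The sum of these maps is a surjection $P\to F$; let $N$ be its kernel. By Lemma 3, $P$ is reduced and the presheaves $H_jN\subset H_jP$ are locally zero. Hence
$$\operatorname{Ext}^m(F,A)\cong\operatorname{Hom}(N,A[m-1]).$$
The right side has a finite filtration by subquotients of the groups $\operatorname{Ext}^{m-1-j}(H_jN,A)$ with $j\ge0$. These vanish by induction. ∎

## 4. Rigidity

**Lemma 5.** *Let $K'/K$ be a finite Galois extension of infinite fields, and $Y$ a smooth, geometrically connected affine $K$-variety of positive dimension. Let $y$ be a zero-cycle of degree $0$ on $Y$ whose points are separable over $K$. Then there is a smooth, geometrically connected $K$-variety $W$, with function field $E$, such that the class of $y$ in $H^S_0(Y_E)$ is a push-forward from $Y_{E\otimes_KK'}$.*

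*Proof.* By (F3) we may assume that $Y$ is an affine curve. With $\hat Y$ and $S$ as in (F2), let $J$ be the generalized Jacobian classifying line bundles of degree $0$ on $\hat Y$ trivialized along $S$. It is an extension of $\operatorname{Pic}^0_{\hat Y/K}$ by $(\operatorname{Res}_{S/K}\mathbb G_m)/\mathbb G_m$. So it is a smooth connected algebraic group, even when $K$ is imperfect [BLR, §§8.1, 8.4, 9.2].

For any finitely generated separable extension $E/K$, the curve $\hat Y_E$ is regular and $S_E$ is reduced. By (F2), $J(E)$ is therefore the degree $0$ part of $H^S_0(Y_E)$. Push-forward along a Galois extension corresponds to the norm, that is, the sum of conjugates.

Let $W$ be the fibre over $[y]$ of the norm map
$$\operatorname{Res}_{K'/K}J_{K'}\to J.$$
Over $K'$ this map is the sum $J^r\to J$, where $r=[K':K]$. So $W_{K'}\cong J_{K'}^{\,r-1}$, and $W$ is smooth and geometrically connected. Its generic point is an element of $J(K(W)\otimes_KK')$ with norm $[y]$. ∎

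For the rest of this section and in §5, **$k$ is finite**. For a presheaf $F$ put
$$\bar F(U)=\varinjlim_LF(U_L),$$
where $L$ runs over the finite extensions of $k$ in $\bar k$. The functor $F\mapsto\bar F$ is exact. It commutes with $C_*$ and with $(-)^0$, the latter because $\pi_0(U_L)=(\pi_0U)_L$.

**Proposition 6.** *Let $F$ be a homotopy invariant presheaf with $F^0=0$ and $\bar F=0$. Then $F$ is locally zero.*

*Proof.* *Step 1: every $a\in F(U)$ vanishes on a cover of a dense open subset of $U$.*

We may assume that $U$ is affine and connected. Replace $k$ by the field of constants of $U$; the restriction of $F$ to schemes over that field satisfies the same hypotheses. So we may assume $U$ geometrically connected. If $\dim U=0$ then $a=0$, so assume $\dim U>0$.

Choose a finite extension $L/k$ with $a|_{U_L}=0$. By (F4), choose a zero-cycle $z$ of degree $1$ on $U$. For a function field $E/k$, a zero-cycle $y$ on $U_E$ is a correspondence from $\operatorname{Spec}E$ to $U$, and so defines $y^*a\in F(E)$. This element has three properties.

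- It depends only on the class of $y$ in $H_0^S(U_E)$, by homotopy invariance.
- It vanishes if $y=z_E$, because $F(k)=0$.
- It vanishes if $y$ is a push-forward from $(U_L)_E$, because $a|_{U_L}=0$.

Let $K=k(U)$, and let $\delta\in U(K)$ be the generic point. Apply Lemma 5 to $Y=U_K$, $y=\delta-z_K$ and $K'=K\otimes_kL$. For the resulting field $E=K(W)$ we get
$$a|_E=\delta_E^*a=(\delta_E-z_E)^*a=0.$$
Spreading out gives a smooth morphism $V\to U$ with $a|_V=0$ whose generic fibre is a dense open subset of $W$. Over a dense open subset of $U$, all its fibres are geometrically irreducible [EGA, 9.7.7]. This proves Step 1.

*Step 2.* Let $F'(U)\subset F(U)$ be the subgroup of sections killed by a cover of $U$. If $a$ is killed by $V\to U$, then $a:\mathbb Z_{tr}(U)\to F$ factors through $H_0\check C(V/U)$, which is locally zero by Lemma 3(a). So $F'$ is stable under correspondences.

The quotient $F/F'$ is homotopy invariant, as is any quotient of a homotopy invariant presheaf. By Step 1 it vanishes on function fields. By (F1), every section of $F$ lies Zariski-locally in $F'$. Since covers compose, $F=F'$. ∎

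## 5. Proof of Theorem B

Let $\varphi\in G$ be the Frobenius. For a discrete torsion $G$-module $B$, evaluation of cocycles at $\varphi$ gives $H^1(G,B)=B/(\varphi-1)B=B_G$, and $H^t(G,B)=0$ for $t>1$.

Put $P_X=\mathbb Z_{tr}(X)\otimes\Lambda$, so that $\bar P_X(U)=\operatorname{Cor}_{\bar k}(U_{\bar k},X_{\bar k})\otimes\Lambda$. The group $G$ permutes the elementary correspondences over $\bar k$, and the orbit sums are the elementary correspondences over $k$. So there is an exact sequence of presheaves
$$0\to P_X\to\bar P_X\xrightarrow{\ \varphi-1\ }\bar P_X\to Q_X\to0,\tag{2}$$
which defines $Q_X$. The source of the map in Theorem B is $C_*Q_X(k)$. The presheaf $Q_{\pi_0X}$ is Artin, so $C_*Q_{\pi_0X}(k)$ is a resolution of $Q_{\pi_0X}(k)=\Lambda^{c(X)}$. It therefore suffices to show that $D(k)$ is acyclic, where
$$D=\operatorname{Cone}\big(C_*Q_X\to C_*Q_{\pi_0X}\big).$$

*The complex $D$ is reduced.* We have $\operatorname{Cor}(U_L,X)=\operatorname{Cor}(U,X_L)$, so $\bar P_X$ is a sequential colimit of presheaves $P_{X_L}$. By Lemma 1 and the stability properties in §2, the map $X\to\pi_0X$ induces $\pi_0$-equivalences on the first three terms of (2). Hence it does so on the fourth. By Lemma 1 again, this remains true after applying $C_*$.

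*The complex $\bar D$ is zero.* By Shapiro's lemma,
$$Q_X(U_L)=H^1\big(\operatorname{Gal}(\bar k/L),\bar P_X(U)\big),$$
and the transition maps are the restrictions. Every class in $H^1$ dies on an open subgroup. So $\bar Q_X=0$, and likewise $\bar Q_{\pi_0X}=0$.

*Conclusion.* Let $F$ be a homology presheaf of the cone of $D^0\to D$. It is homotopy invariant. It satisfies $F^0=0$ by construction, and $\bar F=0$ because $\bar D=0$. By Propositions 6 and 4 it is reduced. So the cone is reduced, and since $D$ is reduced, so is $D^0$.

But $D^0$ is bounded below and its homology presheaves are Artin. If $H_m$ were the lowest nonzero one, truncation would give a nonzero map $D^0\to H_m[m]$. So $D^0$ is acyclic, and $D(k)=D^0(k)$ is acyclic. ∎

## 6. Proof of Theorem A

### The étale groups, and part (1)

Let $k$ be finite or algebraically closed. Represent $M\in DM^{\rm eff}(k,R)$ by a complex of Nisnevich sheaves with transfers whose homology sheaves are homotopy invariant. We claim that
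$$H^M_i(M,R)=H_i(M(k)),\qquad H^{M,\text{ét}}_i(M,R)=H^{-i}(G,M(\bar k)),\tag{3}$$
with $\alpha^*$ the canonical map. The first formula holds because a field has no higher Nisnevich cohomology. The second holds as soon as the étale sheafification $M_{\text{ét}}$ is $\mathbb A^1$-local. We recall the standard proof of this, following [ABV, §1.1].

Let $F$ be a homology sheaf of $M$. The kernel and cokernel of $F\to F\otimes\mathbb Q$ are homotopy invariant and torsion prime to $p$. By Suslin's rigidity theorem [MVW, 7.20], their étale sheafifications are pulled back from $\operatorname{Spec}k$. Their étale cohomology is therefore homotopy invariant [SGA4, XV 2.2]. The étale cohomology of $F\otimes\mathbb Q$ equals its Nisnevich cohomology [MVW, 14.22–14.23], which is homotopy invariant [MVW, 13.8].

So $H^*_{\text{ét}}(-,F_{\text{ét}})$ is homotopy invariant. Smooth $k$-schemes have finite étale cohomological dimension, so the hypercohomology spectral sequence converges even for unbounded $M$ (see [CD, §§1–2] for the unbounded formalism). Hence $M_{\text{ét}}$ is $\mathbb A^1$-local, which proves (3). For $k=\bar k$, formula (3) is part (1).

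### Part (2)

Let $k$ be finite. For a discrete permutation $R[G]$-module $P$, the only cohomology in positive degree is
$$H^e(G,P)=(P\otimes_R\Lambda)_G,$$
and this identification is natural in $P$. For $R=\mathbb Z/n$ this was recalled in §5. For $R=\mathbb Z[1/p]$ it follows from the sequence $0\to P\to P\otimes\mathbb Q\to P\otimes\Lambda\to0$, which stays exact on invariants and whose middle term has no higher cohomology.

Let $X_\bullet$ be a bounded complex of smooth schemes and $R$-linear correspondences. Its motive is $M=\operatorname{Tot}C_*R_{tr}(X_\bullet)$. The complex $M(\bar k)$ consists of permutation modules, and $M(\bar k)^G=M(k)$. The spectral sequence
$$E_1^{s,t}=H^t(G,M_{-s}(\bar k))\Longrightarrow H^{s+t}(G,M(\bar k))$$
converges, since $G$ has finite strict cohomological dimension. It has only the rows $t=0$ and $t=e$. So it gives a long exact sequence, natural in $X_\bullet$:
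$$\cdots\to H_i(M(k))\to H^{-i}(G,M(\bar k))\to H_{i+e}\big((M(\bar k)\otimes_R\Lambda)_G\big)\to H_{i-1}(M(k))\to\cdots.\tag{4}$$

The degree map commutes with correspondences. Applying Theorem B to each term of $X_\bullet$ gives a natural quasi-isomorphism
$$(M(\bar k)\otimes_R\Lambda)_G\to\Lambda^{c(X_\bullet)}.$$
By (1) and (3), the sequence (4) is then the required sequence for $M$.

Finally, $DM^{\rm eff}_{gm}(k,R)$ is the idempotent completion of a localization of the category of such complexes $X_\bullet$ [V1, §2.1 and Theorem 3.2.6]. All terms of the sequence are functors on $DM^{\rm eff}_{gm}(k,R)$. Natural transformations between them descend to the localization and extend uniquely to direct summands, and exactness passes to direct summands. ∎

## 7. A corollary: Kato's conjecture

This section is not needed for Theorem A. It shows that the deep input of the earlier proof is now a consequence, including its $p$-primary part. Here we do use results that rest on Bloch–Kato.

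Let $KH_a(X,\mathbb Z/n)$ be the homology of Kato's complex [Ka], whose term in degree $a$ is $\bigoplus_{x\in X_{(a)}}H^{a+1}_{\text{ét}}(k(x),\mathbb Z/n(a))$.

**Corollary C.** *Let $X$ be smooth and projective over a finite field. Then $KH_a(X,\mathbb Z/n)=0$ for all $a>0$ and all $n\ge1$.*

For $n$ prime to $p$ this is due to Kerz and Saito [KeS]. For the $p$-part, the best results we know of are those of [JS], which cover degrees $a\le4$, and all degrees assuming resolution of singularities.

*Proof.* We may assume $X$ connected, of dimension $d$. Consider the change of topology
$$\rho_i:H^{2d-i}(X,\mathbb Z/n(d))\to H^{2d-i}_{\text{ét}}(X,\mathbb Z/n(d)).$$
The following three facts hold for every $n$, without resolution of singularities.

1. There are exact sequences $0\to\operatorname{coker}\rho_{a-1}\to KH_a(X,\mathbb Z/n)\to\ker\rho_{a-2}\to0$ ([JS], [Ge3, §5]).
2. Over $\bar k$, all the maps $\rho_i$ are isomorphisms [Ge2, Theorem 3.1].
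3. There is an isomorphism $M(X)\cong\underline{\operatorname{Hom}}(M(X),\mathbb Z(d)[2d])$ in $DM^{\rm eff}(k,\mathbb Z)$. This is duality for smooth projective varieties [De, §5] combined with cancellation [V2].

By fact 3, the complexes $C_*\mathbb Z_{tr}(X)(L)\otimes\mathbb Z/n$ and $R\Gamma_{\rm Zar}(X_L,\mathbb Z/n(d))[2d]$ are quasi-isomorphic as complexes of presheaves in the finite extension $L$. By fact 2 and Hochschild–Serre, this identifies $\rho_i$ with the first map of (4) for $M=C_*\mathbb Z_{tr}(X)\otimes\mathbb Z/n$.

Neither (4) nor Theorem B requires $n$ to be prime to $p$. Together they show that $\rho_i$ is bijective for $i\ge0$. The source of $\rho_{-1}$ is $H_{-1}(M(k))=0$. Now apply fact 1. ∎
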